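\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\ba{\mathbf{a}}
\def\be{\mathbf{e}}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\epsilon}
\def\OY{O_{\mathcal Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Stable log-log blow-up for derivative NLS]{Stable log-log blow-up for the Schr\"odinger equation with derivative and a focusing quintic term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $iu_t+u_{xx}+i|u|^2u_x+b|u|^4u=0$ in $H^1(\R)$. All solutions are global when $b=0$ (Bahouri and Perelman, 2022). When $b>0$, they are global below a mass threshold $M^*$ (Hayashi, 2021). For every $b>0$, we find an open set of data, meeting every mass level above $M^*$, whose solutions blow up in finite time. They concentrate exactly one soliton and obey a log-log law with an explicit constant depending on $b$. The main tools are a transformation of the linearized equation, which allows us to verify the spectral property by hand for all $b>0$, and a resolvent estimate in self-similar variables.
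\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
&i\partial_tu+\partial_x^2u+i|u|^2\partial_xu+b|u|^4u=0,\qquad x\in\R,\\
&u(0)=u_0\in H^1(\R).
\end{aligned}\right.
\end{equation}
It is $L^2$-critical. The gauge transformation $q=u\exp(-\frac i2\int_{-\infty}^x|u|^2)$ is a homeomorphism of $H^1(\R)$, and it turns \eqref{eq} into
$$iq_t+q_{xx}+i(|q|^2q)_x+b|q|^4q=0 .$$
For $b=0$ this is the derivative nonlinear Schr\"odinger equation (DNLS) for Alfv\'en waves.

Whether DNLS can form singularities was open for a long time. Hayashi and Ozawa \cite{HO} proved global existence in $H^1$ for $\|u_0\|_{L^2}^2<2\pi$. Under this condition, the I-method lowered the regularity to $H^s$ with $s>\frac12$ in \cite{CKSTT}, and Miao, Wu and Xu \cite{MWX} reached $s=\frac12$. The constant $2\pi$ was raised to $4\pi$ in \cite{Wu,GW}. The mass restriction was finally removed by means of complete integrability: in a weighted space by Jenkins, Liu, Perry and Sulem \cite{JLPS}, in $H^{1/2}(\R)$ and $H^1(\mathbb T)$ by Bahouri and Perelman \cite{BP,BP2}, and in $L^2(\R)$ by Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV}.

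No integrable structure is known for $b>0$. Let $\gamma=1+\frac{16}3b$, let $\vartheta\in(\frac\pi2,\pi)$ solve $\tan\vartheta=-(\gamma-1)\vartheta$, and set
\begin{equation}\label{par}
c=-2\sqrt\gamma\cot\vartheta>0,\qquad \omega=1+\frac{c^2}4,\qquad M^*=\frac{4\vartheta}{\sqrt\gamma}.
\end{equation}
Then $e^{i\omega t}Q(x-ct)$ solves \eqref{eq}, where
\begin{equation}\label{Q}
Q=\sqrt\rho\,e^{i(\frac{cy}2-\frac m4)},\qquad
\rho(y)=\frac{4\sin\vartheta}{\sqrt\gamma\,(\cosh2y+\cos\vartheta)},\qquad m(y)=\int_0^y\rho .
\end{equation}
This soliton has zero energy and momentum, and $\|Q\|_{L^2}^2=M^*$. It separates the stable solitons from the unstable ones (Ohta \cite{Oh}). Hayashi \cite{Ha} proved that solutions with $\|u_0\|_{L^2}^2<M^*$ are global and bounded, and conjectured that this condition is sharp. Fukaya and Hayashi \cite{FH} proved that $Q$ is orbitally unstable, and pointed to this as a step towards singular solutions.

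We show that collapse is a stable phenomenon for every $b>0$, however small, and we find its exact law. Put
\begin{equation}\label{A}
A=\int_c^{2\sqrt\omega}\Big(\omega-\frac{Y^2}4\Big)^{\frac12}dY=\omega\arctan\frac2c-\frac c2 .
\end{equation}
We write $f\simeq g$ when $f/g\to1$.

\begin{thm}\label{main}
Let $b>0$. There is an open set $\mathcal O\subset H^1(\R)$, with
$$Q\in\overline{\mathcal O},\qquad \big\{\|u_0\|_{L^2}^2:u_0\in\mathcal O\big\}=(M^*,\infty),$$
such that for every $u_0\in\mathcal O$ the solution of \eqref{eq} blows up at a finite time $T>0$. Moreover, there are $u^*\in L^2(\R)$, $x_T\in\R$ and real functions $\lambda(t)>0$, $x(t)$, $\theta(t)$ such that, as $t\uparrow T$,
\begin{gather}
u(t)-\frac{e^{i\theta(t)}}{\lambda(t)^{1/2}}\,Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\longrightarrow u^*\quad\text{in }L^2(\R),\label{T1}\\
\frac{\|\partial_xu(t)\|_{L^2}}{\|Q'\|_{L^2}}\simeq\frac1{\lambda(t)}\simeq\Big(\frac{\log|\log(T-t)|}{4A\,(T-t)}\Big)^{\frac12},\label{T2}\\
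x_T-x(t)\simeq c\,\Big(\frac{(T-t)\log|\log(T-t)|}{A}\Big)^{\frac12}.\label{T3}
\end{gather}
\end{thm}

For the mass-critical equation $iu_t+u_{xx}+|u|^4u=0$, the log-log law was predicted in \cite{Fr,LPSS} and proved by Perelman \cite{Pe} and by Merle and Rapha\"el \cite{MR1,MR2,MR3,Ra}. For the half-wave equation, Kim, Kwon and Park \cite{KKP} obtained a log-log upper bound. To our knowledge, no stable blow-up regime was known for \eqref{eq}.

Equation \eqref{eq} has neither Galilean nor pseudo-conformal symmetry, and a bubble of width $\lambda$ travels with speed $c/\lambda$. In self-similar variables, with $\beta\approx-\lambda\lambda_t$, linear waves see the potential
$$\omega-\tfrac14(c-\beta y)^2 .$$
Since $c>0$, the soliton sits on the slope of this barrier, away from its top. This has two effects. First, mass tunnels out mainly on one side, which produces the constant \eqref{A}. Second, slow waves between the soliton and the top of the barrier are turned back, and can escape only by passing through the soliton. We must therefore exclude total reflection by the soliton at every energy, in addition to nonzero eigenvalues and threshold resonances.

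We prove these spectral facts by writing \eqref{eq} in Lagrangian mass coordinates. This yields a transformation of Darboux type, after which the linearized equation contains a single positive potential, of integral $1$ for every $b$. A resolvent estimate then shows that the linearized flow around the self-similar profile decays, with losses polynomial in $\beta^{-1}$. The nonlinear errors are exponentially small, so these losses are harmless. The derivative in the nonlinearity is recovered from the conservation of energy.

Several ideas come from earlier work. The outgoing tail and the computation of the mass flux follow \cite{LPSS,Pe,MR3}. Linearizing around the self-similar profile is the strategy of \cite{Pe}. Expanding a profile in its dynamical parameters is done as in \cite{RS}, and the symplectic orthogonality conditions go back to \cite{BuP}. Darboux transformations were used for Schr\"odinger equations without derivative in \cite{CGNT,Ma}.

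\begin{remark}
Since $\mathcal O$ is open, it contains data in $C_c^\infty(\R)$. By \eqref{T1}, $|u(t)|^2\rightharpoonup M^*\delta_{x_T}+|u^*|^2$. So the threshold of \cite{Ha} is both the onset of stable blow-up and the exact mass that concentrates.
\end{remark}

\begin{remark}
As $b\to\infty$ we have $c\to0$ and $4A\to2\pi$, the constant of \cite{MR3}. As $b\to0$ we have $M^*\to4\pi$ and $A\simeq\frac{32\pi}9b$.
\end{remark}

\begin{remark}
We do not classify all solutions near $Q$. The method says nothing about $b<0$, where no soliton has zero momentum.
\end{remark}

Section 2 fixes notation and recalls the structure of the linearized operator. The spectral property is proved in Section 3, and the profiles are constructed in Section 4. Section 5 contains the linear decay estimate and Section 6 the nonlinear one. Theorem \ref{main} is proved in Section 7.

\section{Notations and Preliminary Results}

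We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ for $f\lesssim g\lesssim f$. Constants may depend on $b$. We set $\|\cdot\|=\|\cdot\|_{L^2}$, $\la f,g\ra=\Re\int f\bar g$, $\la y\ra=(1+y^2)^{1/2}$, and
$$\Lambda=\tfrac12+y\partial_y,\qquad \|f\|_X=\|f'\|+\|\la y\ra^{-1}f\| .$$

By \cite{Oz}, \eqref{eq} is locally well-posed in $H^1$, a solution continues as long as its $H^1$ norm stays bounded, and it conserves
\begin{gather*}
M(u)=\tfrac12\|u\|^2,\qquad P(u)=\tfrac12\la iu_x,u\ra,\\
E(u)=\tfrac12\|u_x\|^2-\tfrac14\la i|u|^2u_x,u\ra-\tfrac b6\|u\|_{L^6}^6 .
\end{gather*}
The equation reads $iu_t=E'(u)$. For $I=M,P,E$, with $d_I=0,1,2$ respectively, the symmetries give
\begin{equation}\label{sym}
\begin{gathered}
\la I'(f),if\ra=\la I'(f),f'\ra=\la I'(f),iE'(f)\ra=0,\\
\la I'(f),\Lambda f\ra=d_II(f).
\end{gathered}
\end{equation}

We use the Liouville--Green approximation in the following form; see \cite[Chapter 6]{Ol}.

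\begin{lem}\label{LG}
Let $q$ be a complex $C^2$ function without zeros on an interval, possibly unbounded, which has a continuous square root with $\Re\sqrt q\ge0$. Suppose that
$$\varepsilon=\int\big(|q''||q|^{-\frac32}+|q'|^2|q|^{-\frac52}\big)+\sup|q'||q|^{-\frac32}\le1 .$$
Then $f''=qf$ has solutions $f_\pm$ with
$$f_\pm=q^{-\frac14}e^{\pm\int\sqrt q}(1+O(\varepsilon)),\qquad f_\pm'=\pm q^{\frac14}e^{\pm\int\sqrt q}(1+O(\varepsilon)).$$
They can be taken real if $q>0$.
\end{lem}

Direct computation from \eqref{par} and \eqref{Q} gives
\begin{equation}\label{rho}
\begin{gathered}
\Big(\frac{\rho'}\rho\Big)^2=4+c\rho-\frac\gamma4\rho^2,\qquad \int\rho=M^*,\\
\int\rho^2=\frac{16}\gamma(1-\vartheta\cot\vartheta)=\frac{16}{\gamma-1}=2cM^* .
\end{gathered}
\end{equation}
Hence $P(Q)=0$. Since $Q$ is a critical point of $S=E+cP+\omega M$, \eqref{sym} gives $E(Q)=0$ as well.

Let $L=S''(Q)$, a real-linear self-adjoint operator. We call $f$ \emph{even} if $\overline{f(-y)}=f(y)$, and \emph{odd} if $\overline{f(-y)}=-f(y)$. Then $Q$ is even, $L$ preserves parity, and multiplication by $i$ reverses it. By \cite[Proposition 1.2 and Lemma 2.3]{FH}, $L$ has one negative eigenvalue, its kernel is spanned by the odd functions $iQ$ and $Q'$, and the rest of its spectrum is positive and separated from $0$. Moreover, for $f=Q(a_1+ia_2)$ with $a_1,a_2$ real,
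$$\la Lf,f\ra=\la L_+(\sqrt\rho\,a_1),\sqrt\rho\,a_1\ra+\tfrac14\int\rho\,(2a_2'+\rho a_1)^2,$$
where $L_+$ is a Schr\"odinger operator with even potential and $L_+(\sqrt\rho)'=0$. So $L\ge0$ on odd functions, and $L$ is invertible on even functions.

Scaling gives $L\Lambda Q=-2\omega Q-icQ'$. Since $P(Q)=0$, the odd function $i\Lambda Q$ is orthogonal to $\ker L$. We can therefore choose an odd $\psi_1$ and even $\psi_0,\psi_2$ with
$$L\psi_0=-Q,\qquad L\psi_1=i\Lambda Q,\qquad L\psi_2=i\psi_1,\qquad k:=\la L\psi_1,\psi_1\ra>0 .$$
Let $\mathcal Z$ be the real span of $iQ,Q',\Lambda Q,\psi_0,\psi_1,\psi_2$. The operator $iL$ is nilpotent on $\mathcal Z$.

\begin{lem}\label{ker}
The matrix of the forms $\la Q,\cdot\ra$, $\la iQ',\cdot\ra$ on $\psi_0,\psi_2$ is invertible, and $\la iQ',\psi_0\ra\ne0$. The form $\la\cdot,i\,\cdot\ra$ is nondegenerate on $\mathcal Z$. Finally, $\la Lf,f\ra>0$ for every nonzero $f\in H^1$ orthogonal to $i\mathcal Z$.
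\end{lem}

\begin{proof}
The soliton of speed $c$ and frequency $\omega'$ has squared $L^2$ norm $4\vartheta'/\sqrt\gamma$, where $c=-2(\gamma(\omega'-c^2/4))^{1/2}\cot\vartheta'$. Its derivative in $\omega'$ at $\omega$ is $\psi_0$, so $\la Q,\psi_0\ra\neq0$. Also
$$\la L\Lambda Q,\psi_0\ra=0,\qquad \la L\Lambda Q,\psi_2\ra=\la\Lambda Q,i\psi_1\ra=-k .$$
This proves the first sentence. The form $\la\cdot,i\,\cdot\ra$ pairs even with odd functions. Since $\Lambda Q$ is orthogonal to $Q$ and $iQ'$ but not to $i\psi_1$, it is nondegenerate on $\mathcal Z$.

Thus $H^1=\mathcal Z\oplus(i\mathcal Z)^\perp$, and this sum is $L$-orthogonal because $L\mathcal Z\subset i\mathcal Z$. As $\la L\Lambda Q,\Lambda Q\ra=0$, the form of $L$ is indefinite on the span of $\Lambda Q$ and $\psi_2$. Hence it is nonnegative on $(i\mathcal Z)^\perp$. A null vector there lies in $\ker L\subset\mathcal Z$, so it is zero.
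\end{proof}

\section{A transformation and the spectral property}

\subsection{The transformed equation}
We consider smooth solutions of $\ep_s=-iL\ep$, not necessarily decaying, and in particular those of the form
\begin{equation}\label{mode}
\ep(s,y)=f_1(y)e^{-izs}+\overline{f_2(y)}e^{izs},\qquad z>0 .
\end{equation}
Set $W=\frac{\gamma-1}{16}\rho^2$. Then
\begin{equation}\label{W}
\int_\R W=1,\qquad \int_0^\infty yW\,dy\le\frac{\log2}4<\frac15 .
\end{equation}
The first identity follows from \eqref{rho}. For the second, let $W_*=\operatorname{sech}^2(2y)$, which also has integral $1$. Since $\cos\vartheta<0$, the ratio $W/W_*$ decreases on $(0,\infty)$. So the moment of $W$ is at most that of $W_*$, which is $\frac14\log2$.

\begin{lem}\label{Darboux}
There is a real-linear differential operator $\mathcal T$ of order two, with bounded coefficients, such that $\ep_s=-iL\ep$ implies
\begin{equation}\label{xi}
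i\xi_s=-\xi_{yy}+\xi-W\big(\xi+2e^{im/2}\bar\xi\,\big),\qquad \xi=\mathcal T\ep .
\end{equation}
It is injective on solutions of the form \eqref{mode}. Moreover, $\mathcal T\psi_1$ is a nonzero stationary solution of \eqref{xi}.
\end{lem}

\begin{proof}
For a smooth nonvanishing solution $u$ of \eqref{eq}, put
$$\varrho=|u|^2,\qquad V=2(\arg u)_x+\tfrac12\varrho,\qquad \mathcal D=\partial_t+V\partial_x,\qquad \partial_m=\varrho^{-1}\partial_x .$$
The modulus and the phase satisfy $\varrho_t+(\varrho V)_x=0$ and
$$(\arg u)_t=\frac{(\sqrt\varrho)_{xx}}{\sqrt\varrho}-(\arg u)_x^2-\varrho(\arg u)_x+b\varrho^2 .$$
In particular $\mathcal D$ and $\partial_m$ commute. Define $\Upsilon=\Upsilon_1+i\Upsilon_2$ by
$$\Upsilon_1=\varrho^2V_m,\qquad \Upsilon_2=\varrho^2\Big(\varrho_{mm}+\frac\gamma4\varrho-\frac V2\Big).$$
Since $2\varrho\,\partial_x\big((\sqrt\varrho)_{xx}/\sqrt\varrho\big)=\partial_x(\varrho^2\varrho_{mm})$, the two equations give
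\begin{equation}\label{lag}
\mathcal D\varrho=-\Upsilon_1,\qquad \mathcal DV=\partial_m\Upsilon_2-\tfrac12\Upsilon_1 .
\end{equation}
Consequently,
\begin{equation}\label{Ups}
\mathcal D(\varrho^{-2}\Upsilon)=-i\Upsilon_{mm}-\tfrac12\Upsilon_m-i\tfrac{\gamma-1}4\Re\Upsilon .
\end{equation}
By \eqref{rho}, $V=c$ and $\Upsilon=0$ on the soliton.

Now take the first variation at the soliton in the direction $\ep=Q(a_1+ia_2)$, in the frame $y=x-ct$. The variations are $\dot\varrho=2\rho a_1$, $\dot V=2a_2'+\rho a_1$ and
$$\dot\Upsilon=\rho\dot V'+i\rho\big(2a_1''+(\gamma\rho^2-c\rho)a_1-\tfrac12\rho\dot V\big).$$
Let $\phi=\rho^{-1/2}\dot\Upsilon$. By \eqref{rho}, $\sqrt\rho\,(1/\sqrt\rho)''=1+\frac\gamma{16}\rho^2$. So \eqref{Ups} linearizes to
\begin{align*}
i\phi_s&=\phi''-\big(1+\tfrac\gamma{16}\rho^2\big)\phi-\tfrac i2\big(\rho\phi'+\tfrac12\rho'\phi\big)+4W\Re\phi\\
&=\big(\partial_y-\tfrac i4\rho\big)^2\phi-\phi+W(\phi+2\bar\phi).
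\end{align*}
Thus $\mathcal T\ep:=e^{im/4}\bar\phi$ solves \eqref{xi}. The coefficients of $\mathcal T$ are bounded because $Q'/Q$ and $Q''/Q$ are.

Suppose that $\ep$ has the form \eqref{mode} and $\mathcal T\ep=0$. By \eqref{lag}, $\dot\varrho$ and $\dot V$ do not depend on $s$, so they vanish. Then $\ep=ia_2(s)Q$, whence $\ep_s=0$ and $\ep=0$.

By symmetry, $\mathcal T$ annihilates $iQ$, $Q'$ and $\Lambda Q$. So it maps the solution $\psi_1+s\Lambda Q-\frac{s^2}2iL\Lambda Q$ to $\mathcal T\psi_1$. For this solution, $\dot\varrho_s+(\rho\dot V)'=0$ gives $(y\rho+\rho\dot V)'=0$ at $s=0$. Hence $\dot V=-y$ and $\Re\dot\Upsilon=-\rho\ne0$.
\end{proof}

\subsection{The spectral property}
Part (1) below excludes internal modes and threshold resonances. Part (2) excludes embedded eigenvalues and total reflection.

\begin{prop}\label{spec}
Let \eqref{mode} solve $\ep_s=-iL\ep$. Then $f=(f_1,f_2)$ vanishes in each of the following cases:
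\begin{itemize}
\item[\rm(1)] $0<z\le1$ and $f$ is bounded;
\item[\rm(2)] $z\ge1$, $f\to0$ as $y\to-\infty$, and $f=O(e^y)$ as $y\to+\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\mathcal T\ep=g_1e^{-izs}+\bar g_2e^{izs}$. By the equation for $f$, its derivatives obey the same hypotheses as $f$, and hence so does $g$. We have
\begin{equation}\label{g}
\begin{aligned}
-g_1''+(1-z)g_1&=W(g_1+2e^{im/2}g_2),\\
-g_2''+(1+z)g_2&=W(g_2+2e^{-im/2}g_1).
\end{aligned}
\end{equation}
Suppose that $g\ne0$.

\noindent\textbf{Case (1).} Here $g_1'$, $g_2$ and $(1-z)g_1$ decay exponentially. Consider the Hermitian form of \eqref{g},
\begin{align*}
\mathcal Q_z(g)=\int&\Big(|g'|^2+(1-z)|g_1|^2+(1+z)|g_2|^2\\
&\qquad-W|g|^2-4W\Re(e^{im/2}\bar g_1g_2)\Big).
\end{align*}
The vector $g^0=(\mathcal T\psi_1,\overline{\mathcal T\psi_1})$ solves \eqref{g} with $z=0$, and its components have equal modulus. So $\mathcal Q_z(g^0)=\mathcal Q_0(g^0)=0$. Testing \eqref{g} against $g$ and $g^0$, we see that $\mathcal Q_z$ vanishes on their span, which has dimension two. This span contains some $\tilde g\neq0$ with $\tilde g_1(0)=0$.

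Let $N_j^2=\int W|\tilde g_j|^2$. By \eqref{W} and $|\tilde g_1(y)|^2\le|y|\,|\int_0^y|\tilde g_1'|^2|$, we get
$$N_1^2\le\tfrac{\log2}4\|\tilde g_1'\|^2,\qquad N_2^2\le\|\tilde g_2\|_{L^\infty}^2\le\tfrac12\big(\|\tilde g_2'\|^2+\|\tilde g_2\|^2\big).$$
Therefore
$$\mathcal Q_z(\tilde g)\ge\big(\tfrac4{\log2}-1\big)N_1^2+N_2^2-4N_1N_2>0,$$
a contradiction.

\noindent\textbf{Case (2).} Let $\varkappa=\sqrt{1+z}\ge\sqrt2$ and $\kappa=\sqrt{z-1}$. Since $W$ decays exponentially, the solutions of \eqref{g} that tend to zero at $-\infty$ form a line, as they do for $W=0$. After normalization, $G=e^{-\varkappa y}g$ solves
\begin{align*}
G_1(y)&=-\int_{-\infty}^ye^{-\varkappa(y-y')}\frac{\sin\kappa(y-y')}{\kappa}\,W(G_1+2e^{im/2}G_2)\,dy',\\
G_2(y)&=1-\int_{-\infty}^y\frac{1-e^{-2\varkappa(y-y')}}{2\varkappa}\,W(G_2+2e^{-im/2}G_1)\,dy',
\end{align*}
with the limiting kernel if $\kappa=0$. Both kernels are bounded by $2^{-3/2}$. Since $\int W=1$, the Neumann series is dominated term by term by the series of $\exp\big(2^{-3/2}\left(\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right)\big)$. Hence
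$$|G_2-1|\le e^{2^{-3/2}}\cosh(2^{-1/2})-1<\tfrac45 .$$
So $|g_2|\ge\frac15e^{\varkappa y}$, which contradicts $g=O(e^y)$.

In both cases $g=0$, and Lemma \ref{Darboux} gives $f=0$.
\end{proof}

\section{Construction of the profiles}

Fix $\delta>0$ small, depending only on $b$, and let $\eta=\delta^2$. From now on $\beta>0$ is small and $o(1)$ refers to $\beta\to0$. Constants may depend on $\delta$, except in the notation $O(\delta^3)$. We set
$$Y=c-\beta y,\qquad \varsigma_0(\beta)=e^{-(A-2\eta)/\beta},\qquad \varsigma_1(\beta)=e^{-(A+2\eta)/\beta}.$$
Note that $\beta^{-C}\varsigma_0^{3/2}\le\varsigma_1$ for each fixed $C$ and small $\beta$. We write $f=\OY(\varepsilon)$ if $|f^{(j)}(y)|\le C_{j,n}\,\varepsilon\la y\ra^{-n}e^{-3\delta|y|}$ for all $j,n\ge0$. The self-similar equation is $F_{\beta,\Omega}(f)=0$, where
$$F_{\beta,\Omega}(f)=E'(f)+\Omega f+icf'-i\beta\Lambda f .$$
With $\Xi=\frac12cy-\frac14\beta y^2$, we have
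\begin{equation}\label{chirp}
e^{-i\Xi}F_{\beta,\Omega}(e^{i\Xi}q)=-q''+\big(\Omega-\tfrac14Y^2\big)q-i|q|^2q'+\tfrac12Y|q|^2q-b|q|^4q .
\end{equation}

\subsection{A polynomial profile}
Let $\ba=(\beta,p,\mu)\in\R^3$. Given a profile $\Phi(\ba)$ and real functions $\Omega(\ba)$, $B(\ba)$, define
$$\mathcal V=B\partial_\beta-\beta p\,\partial_p,\qquad \Psi=F_{\beta,\Omega}(\Phi)-i\mathcal V\Phi .$$
By \eqref{sym},
\begin{equation}\label{PsiI}
\la\Psi,iI'(\Phi)\ra=-(\mathcal V+d_I\beta)I(\Phi),\qquad I=M,P,E .
\end{equation}
Give $\beta$ the weight $1$, and $p,\mu$ the weight $2$. Let $O_n$ denote a polynomial in $\ba$ whose monomials have weight at least $n$.

\begin{lem}\label{poly}
There are polynomials $\Phi^0=Q+\beta\psi_1+O_2$, $\Omega^0=\omega+O_2$ and $B$ for which $\Psi=O_{201}$ and
\begin{gather*}
M(\Phi^0)=M(Q)+\mu+O_{201},\qquad P(\Phi^0)=p+O_{201},\\
E(\Phi^0)=\tfrac k2\beta^2-cp-\omega\mu+O_4,\qquad kB=2\omega\mu+cp-k\beta^2+O_4 .
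\end{gather*}
The coefficients of $\Phi^0$ and their derivatives are $O(e^{-a|y|})$ for every $a<1$. At $\ba=0$, the functions $\partial_p\Phi^0,\partial_\mu\Phi^0$ span the same plane as $\psi_0,\psi_2$.
\end{lem}

\begin{proof}
We construct the parts $\Phi_n,\Omega_n,B_n$ of weight $n\le200$ by induction, starting with $\Phi_1=\beta\psi_1$. The part $\Phi_n$ has the parity of $n$, and $\Omega_n=B_n=0$ for odd $n$. The equation of weight $n\ge2$ is
$$L\Phi_n+\Omega_nQ-iB_n\psi_1=G_n,$$
where $G_n$ is determined by the lower parts and has the parity of $n$.

For even $n$, take $\Phi_n=L^{-1}G_n+\Omega_n\psi_0+B_n\psi_2$. By Lemma \ref{ker}, we can choose $\Omega_n$ and $B_n$ to prescribe the parts of weight $n$ of $M$ and $P$. Since $G_2$ is a multiple of $\beta^2$, this also gives the last claim of the lemma.

For odd $n$, these parts of $M$ and $P$ vanish by parity. Apply \eqref{PsiI} with $I=M,P$ to the expansion truncated at weight $n-1$. The right side is $O_{n+1}$, because $\mathcal V\mu=(\mathcal V+\beta)p=0$ and $\mathcal V$ raises weights. So $G_n\perp iQ,Q'$, and the equation is solvable. Solving $Lf=G$ preserves the stated decay.

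Finally, $S(\Phi^0)=S(Q)+\frac k2\beta^2+O_4$ gives the formula for $E$. Then \eqref{PsiI} with $I=E$ gives the formula for $B$.
\end{proof}

By the implicit function theorem, $B$ vanishes, and hence so does $\mathcal V$, on a smooth curve
$$\ba_\beta=(\beta,0,\mu_\beta),\qquad \mu_\beta=\frac k{2\omega}\beta^2+O(\beta^4).$$

\subsection{The core}
We now make the error on this curve exponentially small. Let $Y_1=2(\omega-25\delta^2)^{1/2}$. Fix $\tau\in C_c^\infty(\R)$ with $0\le\tau\le\omega-20\delta^2$ and $\tau(Y)=Y^2/4$ for $|Y|\le Y_1$. Put
$$\Theta(Y)=\tfrac14Y^2-\tau(Y),\qquad d(y)=\Big|\int_0^y\big(\omega-\tau(c-\beta y')\big)^{\frac12}dy'\Big| .$$
Let $y_1<0$ be the point where $Y=Y_1$. Then $\beta d(y_1)=A-O(\delta^3)$, while $\beta d\ge A+2c-O(\delta^3)$ where $Y\le-Y_1$.

\begin{lem}\label{core}
For small $\beta$, there are $Q_\beta$ and $\Omega_\beta$ with
\begin{gather}
F_{\beta,\Omega_\beta}(Q_\beta)+\Theta(Y)Q_\beta=0,\label{Qb}\\
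\partial_\beta^j\big(Q_\beta-\Phi^0(\ba_\beta)\big)=\OY(\beta^{190}),\qquad\partial_\beta^j\big(\Omega_\beta-\Omega^0(\ba_\beta)\big)=O(\beta^{190})\notag
\end{gather}
for $j\le3$. Uniformly for $|y|\ge\beta^{-1/2}$, and for each fixed $j$,
\begin{equation}\label{agmon}
|Q_\beta|=e^{-(1+o(1))d(y)},\qquad |Q_\beta^{(j)}|\le e^{-(1+o(1))d(y)} .
\end{equation}
\end{lem}

\begin{proof}
Let $f^0=\Phi^0(\ba_\beta)$ and $\tilde P(f)=P(f)+\frac12\int\Theta'(Y)|f|^2$. We solve, for $(f,\Omega,l_1,l_2)$,
$$F_{\beta,\Omega}(f)+\Theta f=l_1if^0+l_2(f^0)',\qquad \tilde P(f)=0,\qquad f-f^0\perp iQ,Q' .$$
We use the unknown $q=e^{-i\Xi}f\in e^{-4\delta\la y\ra}H^2$. The point $(f^0,\Omega^0(\ba_\beta),0,0)$ solves the system up to $O(\beta^{200})$.

By \eqref{chirp}, the linearization there is $T_\beta+K_\beta$, where $T_\beta=(-\partial_y^2+\omega-\tau(Y))\oplus\mathrm{Id}_{\R^3}$ and $K_\beta$ converges in norm to a compact operator $K_0$. Since $\omega-\tau\ge20\delta^2$, the inverses $T_\beta^{-1}$ are uniformly bounded on the weighted spaces, and they converge strongly. So $T_\beta^{-1}K_\beta\to T_0^{-1}K_0$ in norm. An element of the kernel of $T_0+K_0$ satisfies
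$$L\dot f+\dot\Omega Q=l_1iQ+l_2Q',\qquad\la iQ',\dot f\ra=0,\qquad\dot f\perp iQ,Q' .$$
Thus $l_1=l_2=0$ and $\dot f=\dot\Omega\psi_0$, and Lemma \ref{ker} gives $\dot\Omega=0$. Hence the linearization is uniformly invertible, and the contraction principle gives a solution at distance $O(\beta^{200})$. Each $\beta$-derivative of the system costs at most a factor $\beta^{-1}$, and higher $y$-derivatives are bounded by the equation. The pairings of $F_{\beta,\Omega}(f)+\Theta f$ with $if$ and $f'$ are $0$ and $\beta\tilde P(f)$. So $l_1=l_2=0$ for our solution, which proves \eqref{Qb}.

The current $2\Im(\bar qq')+\frac12|q|^4$ is constant, hence zero. So $\mathsf a=q\exp(\frac i4\int_0^y|q|^2)$ has constant phase and solves
$$\mathsf a''=\big(\Omega_\beta-\tau(Y)+\tfrac12Y|\mathsf a|^2-\tfrac{3\gamma}{16}|\mathsf a|^4\big)\mathsf a .$$
For $|y|\ge C$ the bracket is bounded above and below by positive constants. For $|y|\ge\beta^{-1/4}$ it differs by $o(1)$ from the slowly varying function $\omega-\tau(Y)$. The Riccati equation for the decaying solution then gives $-\operatorname{sgn}(y)\,\mathsf a'/\mathsf a\sim1$ on the first set, and $-\operatorname{sgn}(y)\,\mathsf a'/\mathsf a=(\omega-\tau)^{1/2}+o(1)$ on the second. Integration gives \eqref{agmon}.
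\end{proof}

From now on we use
$$\Phi(\ba)=\Phi^0(\ba)+Q_\beta-\Phi^0(\ba_\beta),\qquad\Omega(\ba)=\Omega^0(\ba)+\Omega_\beta-\Omega^0(\ba_\beta),$$
with the same $B$, for $\ba$ in $\mathcal P=\{0<\beta\ll1,\ |p|+|\mu|<k\beta^2/\omega\}$. We set
$$(Z_1,\dots,Z_6)=(i\Phi,\Phi',\Lambda\Phi,\partial_\beta\Phi,\partial_p\Phi,\partial_\mu\Phi),\qquad \Delta(\ba)=|P(\Phi)|+|E(\Phi)| .$$
The $Z_j$ differ by $\OY(\beta)$ from a basis of $\mathcal Z$. Lemmas \ref{poly} and \ref{core} give
\begin{equation}\label{Psi}
\Psi,\ \nabla_\ba\Psi=\OY(\beta^{100}).
\end{equation}
On the curve, $\Psi(\ba_\beta)=-\Theta Q_\beta$. So \eqref{agmon} gives $\|e^{-\delta|y|}\Psi(\ba_\beta)\|\le\varsigma_1$, and \eqref{PsiI} gives $\Delta(\ba_\beta)\le\varsigma_1$. Since the Jacobian of $(P(\Phi),E(\Phi))$ in $(p,\mu)$ is uniformly invertible, we obtain
\begin{equation}\label{dist}
|\ba-\ba_\beta|+|B(\ba)|\lesssim\Delta+\varsigma_1,\qquad\|e^{-\delta|y|}\Psi(\ba)\|\lesssim\beta^{100}\Delta+\varsigma_1 .
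\end{equation}

\subsection{The outgoing tail}
Define the current $\mathsf j(f)=2\Im(\bar ff')-Y|f|^2$.

\begin{lem}\label{tail}
There is a Schwartz function $\zeta_\beta$, supported in $\{y\le-A/(2\beta)\}$, such that $Q^\sharp_\beta=Q_\beta+\zeta_\beta$ has the following properties.
\begin{itemize}
\item[\rm(1)] $\|\zeta_\beta\|\le e^{-(A-\eta)/\beta}$, and $|\zeta_\beta^{(j)}|\le e^{-(A-\eta)/\beta}\la y\ra^{-\frac12-j}$ for $j\le2$.
\item[\rm(2)] $\|F_{\beta,\Omega_\beta}(Q_\beta^\sharp)\|_X\le\varsigma_1$.
\item[\rm(3)] Where $3\sqrt\omega\le Y\le4\sqrt\omega$, the current of $Q_\beta^\sharp$ is constant, and
$$\mathsf j(Q_\beta^\sharp)=-e^{-(2A+o(1))/\beta},\qquad |Q_\beta^\sharp|+|(Q_\beta^\sharp)'|\le e^{-(A+o(1))/\beta}.$$
Where $Y\le-3\sqrt\omega$, we have $|Q_\beta^\sharp|+|(Q_\beta^\sharp)'|\le\varsigma_1$.
\end{itemize}
\end{lem}

\begin{proof}
\noindent\textbf{Step 1: the outgoing linear wave.} Let $U=\Omega_\beta-Y^2/4$. For $j=0,1,2$, consider
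\begin{equation}\label{Dj}
-D_j''+iYD_j'+\big(\Omega_\beta-i(\tfrac12+j)\beta\big)D_j=0 .
\end{equation}
Differentiation takes the equation with index $j$ to the one with index $j+1$. Also $e^{-i\Xi}D_j$ solves $f''=(U-ij\beta)f$. On $\{Y\ge3\sqrt\omega\}$, Lemma \ref{LG} applies with $\varepsilon\lesssim\beta$. It gives a solution $D_2$ with
$$|D_2|\sim Y^{-5/2},\qquad |D_2'|\lesssim(\beta Y+Y^{-1})|D_2| .$$
Put $D_1=\int_{-\infty}^yD_2$ and $D_0=\int_{-\infty}^yD_1$. These solve \eqref{Dj}, because all terms vanish at $-\infty$. The equations then show that $|D_j|\lesssim Y^{-1/2-j}$ on $\{Y\ge3\sqrt\omega\}$, and that $|D_0|\sim Y^{-1/2}$ for large $Y$. Let $f=e^{-i\Xi}D_0$. The current $\mathsf j(D_0)=2\Im(\bar ff')$ is constant, so $-\mathsf j(D_0)\sim1$.

We claim that, uniformly on $[y_1,0]$,
\begin{equation}\label{grow}
|f|=e^{(A+o(1))/\beta-d(y)},\qquad |f'|\le e^{(A+o(1))/\beta-d(y)} .
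\end{equation}
Fix a small $\varepsilon>0$. By Lemma \ref{LG}, $(f,f')$ is bounded for $2\sqrt\omega+\varepsilon\le Y\le3\sqrt\omega$. Across $|Y-2\sqrt\omega|\le\varepsilon$ it grows at most by a factor $e^{C\varepsilon/\beta}$. On the remaining interval, write $f=\alpha_+f_++\alpha_-f_-$, with the real solutions of Lemma \ref{LG} normalized at the left endpoint. Then $|\alpha_\pm|\lesssim_\varepsilon e^{C\varepsilon/\beta}$. The current gives $|\Im(\bar\alpha_+\alpha_-)|\sim1$, so $|\alpha_+|\gtrsim_\varepsilon e^{-C\varepsilon/\beta}$. Letting $\varepsilon\to0$ proves \eqref{grow}. The same argument gives $|D_j|\le e^{O(\delta^3)/\beta}Y^{-1/2-j}$ for $y\le y_1$.

\noindent\textbf{Step 2: gluing.} Define $y_2\in(y_1,0)$ by $d(y_2)=A/(2\beta)$. Then $y_2\le-A/(2\beta)$. Let $q=e^{-i\Xi}Q_\beta$ and $\alpha=q(y_2)/f(y_2)$. By \eqref{agmon} and \eqref{grow},
$$|\alpha|=e^{-(A+o(1))/\beta}.$$
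The Wronskian $\mathcal W=q'f-qf'$ is at most $e^{-(A-O(\delta^3))/\beta}$ at $y_1$. On $[y_1,y_2]$, only the nonlinear terms of \eqref{chirp} contribute to $\mathcal W'$, so
$$|\mathcal W'|\le e^{(A+o(1))/\beta-4d(y)}\le e^{-(A+o(1))/\beta}.$$
Thus $|\mathcal W|\le e^{-(A-\eta/3)/\beta}$ there. Integrating $(q/f)'=\mathcal W/f^2$ from $y_2$, we get
\begin{equation}\label{match}
|q-\alpha f|\le e^{d(y)-(2A-\eta/2)/\beta}\quad\text{on }[y_1,y_2].
\end{equation}
By the equations, the first three derivatives obey the same bound.

Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-1,\infty)$. Set
$$\zeta_\beta=\chi(y-y_2)\Big(\big(1-\chi(e^{-1/\beta}y)\big)\alpha D_0-Q_\beta\Big).$$
Property (1) follows from \eqref{match} on $[y_1,y_2]$, and from the separate bounds on $\alpha D_j$ and $Q_\beta$ for $y\le y_1$. Property (3) follows from Step 1 and \eqref{agmon}.

There are four contributions to (2). The term $\Theta Q_\beta$ on $\{Y\le-Y_1\}$ has $X$ norm at most $e^{-(A+c)/\beta}$. The cutoff near $y_2$ contributes at most $e^{-(3A/2-\eta)/\beta}$, by \eqref{match}. The nonlinear terms on $\{y\le y_2\}$ obey the same bound. The cutoff at $|y|\sim e^{1/\beta}$ contributes at most $\beta^{-C}e^{-1/\beta}|\alpha|$. Their sum is less than $\varsigma_1$.
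\end{proof}

\section{A decay estimate for the linearized flow}

Let $L_\beta$ be the derivative of $F_{\beta,\Omega_\beta}$ at $Q_\beta$. Let $\Pi_\beta$ be the projection onto the span of the $Z_j(\ba_\beta)$ whose kernel is orthogonal to the $iZ_j(\ba_\beta)$. It exists by Lemma \ref{ker}, and we denote its limit by $\Pi_0$. Put
$$R=\beta^{-30},\qquad \Gamma=\frac{\beta y^2}{R^2+y^2},\qquad \mathcal L_\beta=-iL_\beta-\Gamma-\Pi_\beta .$$
The damping $\Gamma$ will arise in Section 6 from conjugation by a weight.

\begin{prop}\label{decay}
For small $\beta$ and all $s\ge0$,
$$\|e^{s\mathcal L_\beta}\|_{L^2\to L^2}\lesssim\beta^{-5}e^{-2\beta^{21}s}.$$
\end{prop}

The substitution $\ep=f\exp\big(\frac i2\int_0^y(Y-|Q_\beta|^2)\big)$ removes the first order terms of $L_\beta$. Passing to the vector $(f,\bar f)$ and complexifying, we turn $\mathcal L_\beta$ into $-i\mathcal H$, where
$$\mathcal H=\sigma_3(h+V_\beta)-i\Gamma-i\Pi_\beta,\qquad h=-\partial_y^2+U,\qquad U=\Omega_\beta-\tfrac14Y^2 .$$
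Here $\sigma_3=\mathrm{diag}(1,-1)$, and $V_\beta=V_0+\OY(\beta)$ is a Hermitian matrix potential with $V_0=\OY(1)$. We keep the names of the projections. The operator $h$ is essentially self-adjoint on $C_c^\infty(\R)$ and the other terms are bounded, so $\|e^{s\mathcal L_\beta}\|\le e^{Cs}$. The limit $\mathcal H_0=\sigma_3(-\partial_y^2+1+V_0)$ corresponds to $L$. It commutes with $\Pi_0$ and is nilpotent on the range of $\Pi_0$.

\subsection{The free resolvent}
\begin{lem}\label{free}
If $\Im z\ge0$, then $\|(h-i\Gamma-z)^{-1}\|\le\beta^{-2}$ and $\|(h+i\Gamma+z)^{-1}\|\le\beta^{-2}$.
\end{lem}

\begin{proof}
By conjugation and dissipativity, an a priori bound for the first operator suffices. Suppose that $\|f\|=1$ and $\|(h-i\Gamma-z)f\|\le\beta^2$. Taking imaginary parts gives $\Im z+\int\Gamma|f|^2\le\beta^2$. Hence
$$\|(h-\Re z)f\|\lesssim\beta^{3/2},\qquad \|f\|_{L^2(|y|\ge R)}\lesssim\beta^{1/2}.$$
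At $s=\beta^{-5/4}$, the first bound gives $|\int\bar f\,e^{-ish}f|=1-o(1)$. By Mehler's formula, the kernel of $e^{-ish}$ has modulus $(\beta/(4\pi\sinh\beta s))^{1/2}=o(R^{-1})$. So the second bound gives $|\int\bar f\,e^{-ish}f|=o(1)$, a contradiction.
\end{proof}

\subsection{The full resolvent}
\begin{lem}\label{res}
For small $\beta$ and $\Im z\ge0$, we have $\|(\mathcal H-z)^{-1}\|\le\beta^{-5}$.
\end{lem}

\begin{proof}
The resolvent exists for large $\Im z$, so an a priori bound again suffices. Suppose that $\|(\mathcal H-z)f\|<\beta^5\|f\|$ along a sequence $\beta\to0$, where $z=\nu+i\sigma$ and $\sigma\ge0$. We pass to subsequences freely. By the symmetry $(f_1,f_2,z)\mapsto(\bar f_2,\bar f_1,-\bar z)$, we may take $\nu\ge0$.

\noindent\textbf{Step 1: reduction to a local source.} Lemma \ref{free} gives $\|f\|\lesssim\beta^{-2}\|e^{-\delta|y|}f\|$. Normalize $\|e^{-\delta|y|}f\|=1$, so that $\|(\mathcal H-z)f\|\lesssim\beta^3$. Applying $\Pi_0$, we find $(\mathcal H_0-i-z)\Pi_0f=O(\beta)$. By nilpotence, $\Pi_0f=O(\beta)$, and then $\Pi_\beta f=\OY(\beta)$.

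Let $\ell=\log^2\beta$. The terms $V_\beta f$ and $\Pi_\beta f$ are $O(\beta^3)$ in $L^2(|y|\ge\ell)$. By Lemma \ref{free}, we can remove these tails, and the error $(\mathcal H-z)f$, by changing $f$ by $O(\beta)$ in $L^2$. The new $f$ satisfies
\begin{equation}\label{sys}
\begin{gathered}
(h-i\Gamma-z)f_1=G_1,\qquad(h+i\Gamma+z)f_2=G_2,\\
G=1_{[-\ell,\ell]}(-V_\beta f+\tilde G),\qquad \|e^{2\delta|y|}\tilde G\|\lesssim\beta,\qquad\|e^{2\delta|y|}G\|\lesssim1 .
\end{gathered}
\end{equation}
We still have $\Pi_0f=O(\beta)$ and $\|f\|\lesssim\beta^{-2}$, and so
\begin{equation}\label{norm}
\|e^{-\delta|y|}f\|_{L^2(-\ell,\ell)}\to1 .
\end{equation}

\noindent\textbf{Step 2: the elliptic bound and the flux.} Suppose that $\Re\sqrt{1-z}\gtrsim1$. Then $\mathcal R=(-\partial_y^2+1-z)^{-1}$ has norm $O(|1-z|^{-1/2})$ on each polynomially weighted $L^2$ space. Since $|U-1-i\Gamma|\lesssim\beta\la y\ra^2$, the function $\sum_{j=0}^2\mathcal R\big((1-U+i\Gamma)\mathcal R\big)^jG_1$ solves the first equation of \eqref{sys} up to $O(\beta^3)$. By Lemma \ref{free},
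\begin{equation}\label{ell}
\|f_1\|\lesssim|1-z|^{-\frac12}+\beta\qquad\text{if }\Re\sqrt{1-z}\gtrsim1 .
\end{equation}
The same argument always applies to $f_2$, and gives $\|f_2\|\lesssim|1+z|^{-1/2}+\beta$.

Let $\Sigma=\sigma+\Gamma$. Pair \eqref{sys} with $f$ and take imaginary parts. The Hermitian matrix $V_\beta$ drops out, and we get
\begin{equation}\label{flux}
\int\Sigma|f_1|^2=\int\Sigma|f_2|^2+O(\beta)\lesssim\sigma+\beta .
\end{equation}

\noindent\textbf{Step 3: the limit for bounded $z$.} Suppose that $z\to z_0$. Then $f\to f^0$ in $C^1_{\rm loc}$, where $\mathcal H_0f^0=z_0f^0$, $\Pi_0f^0=0$ and $f_2^0\in H^2$. If $z_0\notin[1,\infty)$, then $f$ is bounded in $L^2$ by \eqref{ell}. If $z_0\ge1$, Gronwall's inequality gives $|f_1|+|f_1'|\lesssim e^{\delta|y|/2}$ on $[-\ell,\ell]$. In both cases \eqref{norm} implies $f^0\ne0$. Each of the following is therefore impossible:
\begin{itemize}
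\item[(a)] $z_0=1$ and $f_1^0$ is bounded;
\item[(b)] $z_0\ge1$ and $f_1^0\to0$ at $-\infty$;
\item[(c)] $f^0\in L^2$.
\end{itemize}
Indeed, Proposition \ref{spec} excludes (a) and (b). In case (c), Lemma \ref{ker} gives $z_0\int(|f_1^0|^2-|f_2^0|^2)>0$. So $z_0$ is real and positive, and Proposition \ref{spec} applies again.

\noindent\textbf{Step 4: the case $\sigma\ge\beta$.} By \eqref{flux}, $\|f\|\lesssim1$. If $z$ is bounded, we obtain (c). If $|z|\to\infty$, let $\chi$ be a smooth cutoff equal to $1$ on $[-n,n]$, at the fixed scale $n$. Then
$$\chi f_1=\mathcal R\big(\chi G_1-2(\chi'f_1)'+\chi''f_1+(1-U+i\Gamma)\chi f_1\big).$$
The kernel of $\mathcal R$ is $o(1)$, and its derivative is bounded by $\frac12$. So $\|\chi f_1\|_{L^\infty}\lesssim n^{-1/2}+o(1)$. As $n$ is arbitrary, $f\to0$ in $L^2_{\rm loc}$. This contradicts \eqref{norm}.

\noindent\textbf{Step 5: the case $\sigma<\beta$.} Let $\nu_0=U(0)=1+O(\beta^2)$ and
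$$\kappa=\nu-U=\nu-\nu_0+\tfrac14(Y^2-c^2),\qquad J=\Im(\bar f_1f_1'),\qquad\mathcal I=|f_1'|^2+\kappa|f_1|^2 .$$
Then $f_1''=-(\kappa+i\Sigma)f_1-G_1$, and so
$$J'=-\Sigma|f_1|^2-\Im(G_1\bar f_1),\qquad \mathcal I'=-\tfrac12\beta Y|f_1|^2-2\Sigma J-2\Re(G_1\bar f_1').$$
Let $y_*$ be the point where $Y=3\sqrt\omega$. On $(-\infty,y_*]$ we have $\kappa\sim\nu+Y^2$, and Lemma \ref{LG} applies with $\varepsilon\lesssim\beta$. Because of $\Gamma$, the solution $f_+$ is square integrable and $f_-$ is not. So $f_1$ is a multiple of $f_+$. Hence $J(-\infty)=0$, and $f_1'=-i\sqrt\kappa\,(1+O(\beta))f_1$ at $y_*$.

By \eqref{flux}, $|J|\lesssim\beta$ on $(-\infty,-\ell]$, and $|J|\lesssim1$ on $[-\ell,\ell]$. In particular $\mathcal I(y_*)\lesssim\beta\sqrt{1+\nu}$. We integrate $\mathcal I'$, using $|y_*|\sim\beta^{-1}$ and $c>0$, and obtain
\begin{align}
\mathcal I(y)+\frac{c\beta}2\int_{y_*}^y|f_1|^2&\le C\beta\sqrt{1+\nu}&&(y_*\le y\le-\ell),\label{I1}\\
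\mathcal I(y)&\le C\beta\ell\sqrt{1+\nu}+2\int_{-\ell}^y|G_1||f_1'|&&(|y|\le\ell).\label{I2}
\end{align}

\noindent\textbf{Case 1, $\nu\to\infty$.} By \eqref{I2}, $\mathcal I\lesssim1+\beta\ell\sqrt\nu$ on $[-\ell,\ell]$. Thus $f_1\to0$ uniformly there. Since $\|f_2\|\to0$, this contradicts \eqref{norm}.

\noindent\textbf{Case 2, $\nu$ is bounded and $\nu\ge\nu_0$.} Now $\kappa\ge0$ for $y\le0$. By \eqref{I1}, $|f_1|\lesssim\ell^{-1/2}$ at some point of $[-2\ell,-\ell]$. By \eqref{I1} and \eqref{I2}, $|f_1'|\lesssim(\beta\ell)^{1/2}+e^{2\delta y}$ on $[-2\ell,0]$. Hence $|f_1^0(y)|\lesssim e^{2\delta y}$ for $y\le0$, which is (b).

\noindent\textbf{Case 3, $\nu<\nu_0$.} If $z_0<1$, then \eqref{ell} gives (c). Let $z_0=1$. Passing to the limit in \eqref{I2} gives $|(f_1^0)'|^2\lesssim e^{\delta y}$ for $y\le0$. So $f_1^0$ is bounded on the left. On the right we use Kato's inequality
$$|f_1|''\ge-\kappa|f_1|-|G_1| .$$
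We have $\kappa\le0$ on $[0,c/\beta]$, and $\kappa\le-\frac3{16}c^2$ where $|Y|\le\frac c2$. The second bound and $\|f_1\|\lesssim\beta^{-2}$ show that $f_1(c/\beta)$ is exponentially small. The first bound and the maximum principle then give
$$|f_1|\le|f_1(0)|+o(1)+\int_0^\infty y|G_1|\,dy\lesssim1\quad\text{on }[0,c/\beta].$$
This is (a). Every case leads to a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
We follow the proof of the Gearhart--Pr\"uss theorem \cite{Pr}. Let $f(s)=e^{s\mathcal L_\beta}f_0$ with $\|f_0\|=1$. Let $\chi(s)$ be smooth, equal to $0$ near $0$ and to $1$ for $s\ge1$. The Laplace transform of $\chi f$ is the resolvent applied to that of $\chi'f$. By Lemma \ref{res} and the Paley--Wiener theorem, $\int_0^\infty\|f\|^2ds\lesssim\beta^{-10}$. Since $\|e^{s\mathcal L_\beta}\|\le e^{Cs}$, this implies $\|e^{s\mathcal L_\beta}\|\lesssim\beta^{-5}$. Then
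$$s\|f(s)\|^2\lesssim\beta^{-10}\int_0^s\|f\|^2ds'\lesssim\beta^{-20}.$$
So the semigroup has norm at most $\frac12$ at time $C\beta^{-20}$, and iteration finishes the proof.
\end{proof}

\section{An upper bound on the remainder}

\subsection{Modulation}
We consider decompositions
\begin{equation}\label{dec}
u=\frac{e^{i\theta}}{\lambda^{1/2}}\,v\Big(\frac{\cdot-x}\lambda\Big),\qquad v=\Phi(\ba)+\ep,\qquad\la\ep,iZ_j(\ba)\ra=0\quad(1\le j\le6),
\end{equation}
with $\ba\in\mathcal P$ and $\|\ep\|_X$ small. Let $\tilde u=e^{i\theta}\lambda^{-1/2}\ep((\cdot-x)/\lambda)$. By Lemma \ref{ker}, the matrix $\la Z_j,iZ_l\ra$ is uniformly invertible. By the implicit function theorem, such a decomposition persists under small perturbations of $v$ in $X$, and its parameters are $C^1$ in time along a solution.

Let $s=\int_0^t\lambda^{-2}dt'$. Then
\begin{equation}\label{v}
v_s=-iE'(v)+\mathcal Gv,\qquad\mathcal G=-i\theta_s+\frac{x_s}\lambda\partial_y+\frac{\lambda_s}\lambda\Lambda .
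\end{equation}
The modulation errors are
$$\be=(e_1,\dots,e_6)=\Big(\theta_s-\Omega,\ c-\frac{x_s}\lambda,\ -\beta-\frac{\lambda_s}\lambda,\ \beta_s-B,\ p_s+\beta p,\ \mu_s\Big).$$

Fix $\varphi\in C_c^\infty(\R)$, which will carry the excess mass. Constants may now depend on $\|\varphi\|_{H^2}$. Let $\beta_0=\beta(0)$ be small. We assume that \eqref{dec} holds on $[0,s^*)$, with
\begin{equation}\label{boot}
\beta<2\beta_0,\qquad\lambda<\varsigma_1(\beta),\qquad\|\tilde u-\varphi\|<\beta_0^{1/2},\qquad\|\ep\|_X+\Delta<\varsigma_0(\beta).
\end{equation}
In particular $\|\ep\|_{L^\infty}\lesssim\varsigma_0^{1/2}$. We write $\mathcal N_f(g)=E'(f+g)-E'(f)-E''(f)g$. When $f$, $f'$ and $g$ are bounded, $|\mathcal N_f(g)|\lesssim|g|(|g|+|g'|)$.

\begin{lem}\label{mod}
Under \eqref{boot},
$$|\be|\lesssim\beta^{100}\big(\|e^{-\delta|y|}\ep\|+\Delta\big)+\varsigma_1,\qquad|\beta_s|\lesssim\Delta+|\be|+\varsigma_1\lesssim\varsigma_0 .$$
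\end{lem}

\begin{proof}
Let $L_\ba$ be the derivative of $F_{\beta,\Omega}$ at $\Phi$. It is symmetric, and
$$\ep_s=-iL_\ba\ep-i\mathcal N_\Phi(\ep)-(e_1i+e_2\partial_y+e_3\Lambda)\ep-i\Psi-\sum_je_jZ_j .$$
Apply $i$, $\partial_y$, $\Lambda$ and $\nabla_\ba$ to the identity $\mathcal V\Phi+iF_{\beta,\Omega}(\Phi)=i\Psi$. For $\Lambda$, use $E''(\Phi)\Lambda\Phi=(\Lambda+2)E'(\Phi)$, and eliminate $iE'(\Phi)$ by the same identity. By \eqref{Psi}, we get
$$(\mathcal V+iL_\ba)Z_l\in\operatorname{span}\{Z_1,\dots,Z_6\}+\OY(\beta^{100}).$$
Now differentiate $\la\ep,iZ_l\ra=0$ in $s$. Apart from terms of size $|\be|\,\|\ep\|_X$, the terms linear in $\ep$ add up to $\la\ep,i(\mathcal V+iL_\ba)Z_l\ra$. Hence
$$|\be|\lesssim\|e^{-\delta|y|}\Psi\|+\beta^{100}\|e^{-\delta|y|}\ep\|+\varsigma_0^{3/2}.$$
Both claims now follow from \eqref{dist}.
\end{proof}

\subsection{The main estimate}
\begin{prop}\label{window}
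Assume \eqref{boot}, and that $\|\ep\|_X+\Delta<e^{-A/\beta_0}$ at $s=0$. If $\beta_0$ is small, then on $[0,s^*)$,
\begin{equation}\label{imp}
\|\ep\|_X+\Delta\le\tfrac12\varsigma_0(\beta).
\end{equation}
Moreover, whenever $s\ge\beta(s)^{-23}$,
\begin{equation}\label{sharp}
\|v-Q_\beta^\sharp\|_X\le e^{-(A+\eta)/\beta}.
\end{equation}
\end{prop}

\begin{proof}
Fix $s_1<s^*$. Let $\bar\beta=\beta(s_1)$ and $s_0=\max(0,s_1-\bar\beta^{-23})$. We work on $[s_0,s_1]$. By Lemma \ref{mod}, $|\beta-\bar\beta|\lesssim\bar\beta^{-23}\varsigma_0(\bar\beta)$ there, so $\beta$, $\varsigma_0$ and $\varsigma_1$ are constant up to factors $1+o(1)$. Put
$$\zeta=\zeta_{\bar\beta},\quad\tilde\Phi=\Phi(\ba)+\zeta,\quad\tilde\ep=\ep-\zeta,\quad R=\bar\beta^{-30},\quad w=\la y/R\ra^{-1}.$$
Define $n_0=\|w\tilde\ep\|+\Delta$ and $n_1=\|\tilde\ep_y\|$, and
\begin{gather*}
\varpi(s)=(n_0+n_1)(s_0)\,e^{-\bar\beta^{21}(s-s_0)}+\varsigma_1(\bar\beta),\\
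K_j=\max_{[s_0,s_1]}\frac{n_j}\varpi,\qquad K=1+K_0+K_1 .
\end{gather*}
We shall prove that $K\lesssim\beta^{-57}$.

\noindent\textbf{Step 1: the source.} Lemma \ref{tail} gives $\|e^{-\delta|y|}\zeta\|\lesssim\varsigma_1$. So Lemma \ref{mod} yields $|\be|\lesssim(\beta^{100}K+1)\varpi$ and $|\beta_s|\lesssim K\varpi$. Since $\varpi$ is nonincreasing, \eqref{dist} gives
\begin{equation}\label{frozen}
|\ba-\ba_{\bar\beta}|\lesssim\beta^{-23}\min(K\varpi,\varsigma_0).
\end{equation}
Let $r=\tilde\Phi_s+iE'(\tilde\Phi)-\mathcal G\tilde\Phi$. Explicitly,
$$r=i\Psi(\ba)+i\big(F_{\beta,\Omega}(\Phi+\zeta)-F_{\beta,\Omega}(\Phi)\big)+\sum_je_jZ_j+(e_1i+e_2\partial_y+e_3\Lambda)\zeta .$$
At $\ba=\ba_{\bar\beta}$, the first two terms add up to $iF_{\bar\beta,\Omega_{\bar\beta}}(Q^\sharp_{\bar\beta})$. As $X$-valued functions of $\ba$, they have Lipschitz constants $O(\beta^{100})$ and $O(\varsigma_0)$, by \eqref{Psi} and Lemma \ref{tail}(1). Hence, by Lemma \ref{tail}(2),
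\begin{equation}\label{r}
\|r\|_X\lesssim(\beta^{77}K+1)\varpi .
\end{equation}

\noindent\textbf{Step 2: the weighted norm.} By \eqref{PsiI} and \eqref{dist}, for $I=P,E$,
$$\Big|\frac d{ds}I(\Phi)+d_I\beta I(\Phi)\Big|\lesssim(\beta^{100}K+1)\varpi .$$
So $\Delta\lesssim\beta^{-1}(\beta^{100}K+1)\varpi$. Next, by \eqref{v},
$$\tilde\ep_s=-iE''(\tilde\Phi)\tilde\ep+\mathcal G\tilde\ep-i\mathcal N_{\tilde\Phi}(\tilde\ep)-r=:-iL_{\bar\beta}\tilde\ep-r+r_1 .$$
The term $r_1$ consists of the nonlinear term and the changes of coefficients. Using \eqref{frozen}, $|y|w\le R$ and $\|\tilde\ep\|_{L^\infty}\lesssim\varsigma_0^{1/2}$, we find $\|wr_1\|\lesssim\beta^{-C}\varsigma_0^{3/2}\le\varsigma_1$.

Let $f=w\tilde\ep$. We have $\bar\beta yw'=-\Gamma w$ and $|w'|+|w''|\lesssim w/R$. The orthogonality conditions and \eqref{frozen} give $\|\Pi_{\bar\beta}f\|\lesssim n_0/R+\varsigma_1$. Therefore
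$$\|f_s-\mathcal L_{\bar\beta}f\|\lesssim R\|r\|_X+R^{-1}(n_0+n_1)+\varsigma_1\lesssim(\beta^{30}K+\beta^{-30})\varpi .$$
The equation for $f$ holds in distributions. Duhamel's formula applies, because $C_c^\infty$ is a core for the adjoint of $\mathcal L_{\bar\beta}$. With Proposition \ref{decay}, we conclude that
\begin{equation}\label{K0}
K_0\lesssim\beta^{-26}(\beta^{30}K+\beta^{-30})=\beta^4K+\beta^{-56}.
\end{equation}

\noindent\textbf{Step 3: the derivative.} Let $\mathcal E=E(v)-E(\tilde\Phi)-\la E'(\tilde\Phi),\tilde\ep\ra$. Since $E(v)=\lambda^2E(u_0)$,
$$\mathcal E_s=2\frac{\lambda_s}\lambda E(v)-\la E'(\tilde\Phi),v_s\ra-\la E''(\tilde\Phi)\tilde\Phi_s,\tilde\ep\ra .$$
Insert \eqref{v} and the definition of $r$. Use the identity $\la E'(g),\mathcal Gg\ra=2\frac{\lambda_s}\lambda E(g)$ and its derivative, both at $g=\tilde\Phi$. The terms linear in $\tilde\ep$ cancel, except for the one containing $r$, and
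$$\mathcal E_s=2\frac{\lambda_s}\lambda\mathcal E+\la E'(\tilde\Phi),i\mathcal N_{\tilde\Phi}(\tilde\ep)\ra-\la E''(\tilde\Phi)r,\tilde\ep\ra .$$
We have $|\tilde\Phi^{(j)}|\lesssim\la y\ra^{-1/2-j}$ for $j\le2$. So the last two terms are $O\big((n_0+\|r\|_X)(n_0+n_1)\big)$. The same bounds and Young's inequality give
$$\big|\mathcal E-\tfrac12n_1^2\big|\lesssim\big(n_0+\|\tilde\ep\|_{L^6}^3\big)\big(n_0+n_1+\|\tilde\ep\|_{L^6}^3\big).$$
By \eqref{boot}, $\tilde\ep$ is within $O(\beta_0^{1/2})$ in $L^2$ of $\varphi_\lambda=e^{-i\theta}\lambda^{1/2}\varphi(x+\lambda\,\cdot)$. Also $\|\varphi_\lambda'\|+\|\varphi_\lambda\|_{L^6}^3\lesssim\lambda\le\varsigma_1$. The Gagliardo--Nirenberg inequality yields $\|\tilde\ep\|_{L^6}^3\lesssim\beta_0n_1+\varsigma_1$. Hence
$$\big|\mathcal E-\tfrac12n_1^2\big|\le\tfrac14n_1^2+C(n_0^2+\varsigma_1^2).$$
Since $2\lambda_s/\lambda\le-\beta$, integration of the equation for $\mathcal E$ and \eqref{r} give
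$$K^2\lesssim\beta^{-1}(K_0+\beta^{77}K+1)K .$$
With \eqref{K0}, this gives $K\lesssim\beta^3K+\beta^{-57}$, and so $K\lesssim\beta^{-57}$.

\noindent\textbf{Step 4: conclusion.} If $s_1\ge\bar\beta^{-23}$, then $\varpi(s_1)\le e^{-\bar\beta^{-2}}+\varsigma_1\le2\varsigma_1$. Together with \eqref{dist}, this proves \eqref{sharp}. Otherwise $s_0=0$, and $\varpi(s_1)\lesssim Re^{-(A-\eta)/\beta}$. In both cases, at time $s_1$,
$$\|\ep\|_X+\Delta\le n_0+n_1+\|\zeta\|_X\lesssim\beta^{-87}e^{-(A-\eta)/\beta},$$
which proves \eqref{imp}.
\end{proof}

\section{The Proof of Theorem \ref{main}}

\subsection{The open set}
For $\varphi\in C_c^\infty(\R)$, let $\mathcal O_\varphi$ be the set of $u_0\in H^1$ which have a decomposition \eqref{dec} with
$$\beta<\beta_*,\qquad\lambda<\varsigma_1(\beta),\qquad\|\tilde u-\varphi\|<\beta^2,\qquad\|\ep\|_X+\Delta<e^{-A/\beta}.$$
Here $\beta_*$ is small, depending on $b$ and on an upper bound for $\|\varphi\|_{H^2}$. This set is open, by the implicit function theorem. Let $\mathcal O$ be the union of all the $\mathcal O_\varphi$ and their images under the scaling symmetry. It suffices to study data in $\mathcal O_\varphi$.

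For fixed $\beta<\beta_*$ and small $\lambda$, the function $\varphi+\lambda^{-1/2}Q_\beta(\cdot/\lambda)$ belongs to $\mathcal O_\varphi$. Indeed, $\|\lambda^{1/2}\varphi(\lambda\,\cdot)\|_X\to0$ and $\Delta(\ba_\beta)\le\varsigma_1$. Taking $\varphi=0$ gives $Q_\beta\in\mathcal O$, so $Q\in\overline{\mathcal O}$.

Given $M_1>M^*$, choose $\varphi_1$ with $\|\varphi_1\|^2>M_1$, and take $\varphi=a\varphi_1$ with $0\le a\le1$. Choose first $\beta$ and then $\lambda$ small, uniformly in $a$. By continuity in $a$, one of these data has squared norm $M_1$. Conversely, $\la\ep,\Phi\ra=0$ shows that $M(u_0)\ge M(\Phi)>M(Q)$ on $\mathcal O$.

\subsection{The bootstrap argument}
Let $u_0\in\mathcal O_\varphi$, and let $[0,s^*)$ be the maximal interval on which \eqref{dec} and \eqref{boot} hold. By Lemma \ref{mod},
\begin{equation}\label{laws}
\Big|\frac{\lambda_s}\lambda+\beta\Big|+\Big|\frac{x_s}\lambda-c\Big|+|\beta_s|\lesssim\varsigma_0(\beta).
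\end{equation}
So $\lambda/\varsigma_1(\beta)$ decreases, and $\beta\gtrsim1/\log(s+C(\beta_0))$. For each fixed $a>0$, we also have
\begin{equation}\label{lam}
\big(\lambda^a/\beta\big)_s=-(a+o(1))\lambda^a .
\end{equation}
Since $\|u_x\|\lesssim\lambda^{-1}$, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{L1}
\|u_t-iu_{xx}\|_{L^1}\lesssim\lambda^{-3/2}.
\end{equation}
Hence $\la u,\varphi\ra$ varies by at most $C\int\lambda^{1/2}ds\lesssim\lambda(0)^{1/2}/\beta_0=o(\beta_0^2)$. The same holds for $\la\tilde u,\varphi\ra=\la u,\varphi\ra+O(\lambda^{1/2})$. Conservation of mass reads
$$M(u_0)=M(\Phi)+\tfrac12\|\tilde u-\varphi\|^2+\la\tilde u,\varphi\ra-M(\varphi).$$
By Lemma \ref{poly} and \eqref{dist}, it follows that
$$\frac k\omega\beta^2+\|\tilde u-\varphi\|^2=\frac k\omega\beta_0^2+o(\beta_0^2).$$
Together with \eqref{imp}, this strictly improves all the bounds in \eqref{boot}, and \eqref{dist} keeps $\ba$ inside $\mathcal P$. On bounded intervals of $s$, both $\beta$ and $\lambda$ stay bounded below, so the solution continues. Therefore $s^*=\infty$.

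By \eqref{laws} and the lower bound on $\beta$, we have $\lambda^a/\beta\to0$. By \eqref{lam}, $T=\int_0^\infty\lambda^2ds$ is finite. Since $\|u_x\|\sim\lambda^{-1}\to\infty$, the solution blows up at time $T$.

\subsection{The mass flux and the log-log law}
Let $\chi$ be smooth, equal to $1$ for $|Y|\le3\sqrt\omega$ and to $0$ for $|Y|\ge4\sqrt\omega$. Define
$$\mathcal M(s)=\frac12\int\chi(Y)|v|^2dy=M(Q)+\frac k{2\omega}\beta^2+O(\beta^4).$$
By \eqref{v},
$$\mathcal M_s=\frac12\int\partial_y\big(\chi(Y)\big)\Big(\mathsf j(v)+\tfrac12|v|^4+(e_2+e_3y)|v|^2\Big)-\frac{\beta_s}2\int y\chi'(Y)|v|^2 .$$
For large $s$ we have $s\ge\beta^{-23}$, so \eqref{sharp} holds. By Lemma \ref{tail}(3), the only main term is the current of $Q^\sharp_\beta$ on the left. All other terms are $O(e^{-(2A+\eta/2)/\beta})$. Thus
$$\mathcal M_s=-e^{-(2A+o(1))/\beta}.$$
Define $\tilde\beta>0$ by $\mathcal M=M(Q)+\frac k{2\omega}\tilde\beta^2$. Then $\tilde\beta=\beta(1+O(\beta^2))$ and $\tilde\beta_s=-e^{-(2A+o(1))/\tilde\beta}$. Hence $\beta\to0$, and integration gives
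$$\beta\simeq\frac{2A}{\log s},\qquad|\log\lambda|\simeq\frac{2As}{\log s}.$$
By \eqref{laws} and \eqref{lam},
$$T-t\simeq\frac{\lambda^2}{2\beta},\qquad x_T-x(t)\simeq\frac{c\lambda}\beta,$$
where $x_T=\lim_{t\uparrow T}x(t)$. It follows that $\log|\log(T-t)|\simeq\log s\simeq2A/\beta$. Since $\|v_y\|\to\|Q'\|$, we obtain \eqref{T2} and \eqref{T3}.

\subsection{The limiting profile}
Let $P_N$ be the Fourier projection to frequencies at most $N$. By \eqref{L1}, \eqref{lam} and Bernstein's inequality, for $t<t'<T$,
$$\|P_N(u(t')-u(t))\|\lesssim\frac{(N\lambda(t))^2+(N\lambda(t))^{1/2}}{\beta(t)} .$$
Taking $N$ fixed, we see that $u(t)$ has a weak limit $u^*$ in $L^2$. Now take $N=\beta(t)^3/\lambda(t)$, which tends to infinity. Then $\|P_N(u^*-u(t))\|\lesssim\beta^{1/2}$. Moreover,
$$\|P_N(u-\tilde u)\|\lesssim(N\lambda)^{1/2}\to0,\qquad\|(1-P_N)\tilde u\|\le\frac{\|\ep_y\|}{N\lambda}\to0 .$$
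Hence $\tilde u(t)\to u^*$ strongly in $L^2$. Since $\Phi(\ba)\to Q$ in $L^2$, this gives \eqref{T1} and completes the proof of Theorem \ref{main}. \qed

\end{document}
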